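\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Blow-up on general submanifolds]{Blow-up of the nonlinear Schr\"odinger equation on general submanifolds and their compact subsets}
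\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing equation
\[
i\partial_tu+\Delta u+|u|^{p-1}u=0
\]
on $\R^n$ or on a closed Riemannian manifold. Let $K$ be any smooth embedded submanifold of codimension $d$, $1\le d\le n-1$, and let $E$ be any nonempty compact subset of $K$. Suppose that $p$ is slightly larger than $1+\frac4d$, or that $p=d=3$. We construct a smooth solution of finite energy which blows up in finite time exactly on $E$. The same holds for every $p$ between the mass-critical and energy-critical exponents of $\R^d$ for which a radial self-similar profile of finite energy exists. In particular ellipses, knots, arcs and Cantor sets occur as blow-up sets. To our knowledge, all earlier blow-up sets of positive dimension were orbits of a symmetry group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

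The subject of this paper is the formation of singularities for the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u+|u|^{p-1}u=0\quad\text{on }M.
\end{equation}
Here $M$ is $\R^n$ or a closed Riemannian manifold of dimension $n$, the function $u$ is complex valued, and $p>1$. The \emph{blow-up set} of a smooth solution on $[-T,0)\times M$ is the set of points having no neighbourhood on which $u(t)$ stays bounded as $t\uparrow0$.

When $M=\R^n$ and $p\ge1+\frac4n$, the virial argument \cite{Gl} shows that many solutions become singular, but it does not say where. For $p=1+\frac4n$, Merle \cite{Me} constructed solutions which blow up on any prescribed finite set, and Fan \cite{Fa} did so in the log-log regime. For slightly larger $p$, Merle--Rapha\"el--Szeftel \cite{MRS1} obtained stable self-similar blow-up at a point. \emph{This leaves the question of which infinite sets are blow-up sets, and first of all whether a solution can blow up on a curve or a surface of arbitrary shape.}

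The first example of positive dimension is due to Rapha\"el \cite{Ra}, who found radial solutions of the quintic equation in $\R^2$ blowing up on a circle. Rapha\"el--Szeftel \cite{RS} extended this to spheres in $\R^n$. Holmer--Roudenko \cite{HR} and Zwiers \cite{Zw} obtained a circle for the cubic equation in $\R^3$, and Godet \cite{Go} treated rotationally symmetric surfaces. For $p>5$, radial solutions which blow up on a sphere with a one-dimensional self-similar profile were observed numerically by Baruch--Fibich--Gavish \cite{BFG}. There are also solutions concentrated on a sphere which collapses to a point \cite{MRS2,HPR}. In all these works a symmetry removes the variables along the concentration set. We know of no earlier smooth finite energy solution of \eqref{nls} which blows up on an ellipse, on an arc or on a Cantor set.

More is known for some other equations. Kichenassamy--Littman \cite{KL} prescribed blow-up surfaces for semilinear wave equations. Cazenave--Martel--Zhao realized arbitrary compact blow-up sets for the subcritical wave equation \cite{CMZ2} and for a Schr\"odinger equation with a non-conservative source term \cite{CMZ1}. These constructions perturb a singular solution of the ordinary differential equation obtained by dropping the Laplacian. For \eqref{nls} that equation preserves $|u|$, so dispersion has to take part in the singularity.

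Our starting point is the work of Mahmoudi--Subiabre S\'anchez--Yao \cite{MSY} on standing waves concentrating along a submanifold $K$ of arbitrary dimension, which builds on \cite{MM,DKW}. They place a lower dimensional solution in each normal fibre of $K$ and expand the equation in Fermi coordinates. They then improve the approximation to any order, inverting at each step only the linearized operator of the fibre. The full linearized operator has an unbounded number of bad modes along $K$, but its inverse loses only a fixed power of the small parameter, and a sufficiently accurate approximation compensates for the loss.

We apply this idea with the time to blow-up as the small parameter and a self-similar solution in the fibres. The potential in the linearized equation then has size $|t|^{-1}$. Hence a perturbation can be amplified by at most a fixed power of $|t|$, whatever its frequency along $K$. The main task is to solve \eqref{nls} up to an error which vanishes to infinite order at $t=0$ on all of $M$.

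To describe the solution in the fibres, let $d\ge1$ and put
\[
\alpha=\frac2{p-1},\qquad s_c=\frac d2-\alpha .
\]
For $\omega\in\R$, the function
\begin{equation}\label{U}
U(\sigma,z)=\sigma^{-\frac\alpha2-i\omega}\,Q\big(z/\sqrt\sigma\big),\qquad \sigma=-t>0,\quad z\in\R^d,
\end{equation}
solves \eqref{nls} on $\R^d$ if and only if $Q=Q(\xi)$ satisfies
\begin{equation}\label{Q}
\Delta Q+\frac i2\big(\alpha Q+\xi\cdot\nabla Q\big)-\omega Q+|Q|^{p-1}Q=0 .
\end{equation}

\begin{definition}
The pair $(d,p)$ is \emph{admissible} if $0<s_c<1$ and, for some $\omega\in\R$, equation \eqref{Q} has a nonzero, bounded, radial solution $Q\in C^2(\R^d)$ with $\nabla Q\in L^2(\R^d)$.
\end{definition}

We use two existence results for the equation
\begin{equation}\label{Psi}
\Delta\Psi-\Psi+ib\big(\alpha\Psi+\xi\cdot\nabla\Psi\big)+|\Psi|^{p-1}\Psi=0\quad\text{in }\R^d .
\end{equation}
\begin{itemize}
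\item[(A)] (Bahri--Martel--Rapha\"el \cite{BMR}.) For each $d\ge1$ there is $\e_d>0$ with the following property. If $0<p-1-\frac4d<\e_d$, then for some $b>0$ equation \eqref{Psi} has a nonzero radial solution in $\dot H^1\cap C^2$ which tends to zero at infinity.
\item[(B)] (Donninger--Sch\"orkhuber \cite{DS}, by a computer-assisted proof.) If $d=p=3$, then for some $b>0$ equation \eqref{Psi} has a nonzero radial solution in $\dot H^1\cap L^4\cap C^\infty$.
\end{itemize}
Take $Q(\xi)=(2b)^{-\alpha/2}\Psi(\xi/\sqrt{2b})$ and $\omega=1/(2b)$, and decrease $\e_d$ so that $s_c<1$. Then all the pairs in (A) and (B) are admissible. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be $\R^n$ or a closed Riemannian manifold of dimension $n$. Let $1\le d\le n-1$ and let $(d,p)$ be admissible. Let $K\subset M$ be a smooth embedded submanifold of codimension $d$, without boundary and not necessarily compact, and let $E\subset K$ be nonempty and compact. Then for some $T>0$ equation \eqref{nls} has a solution
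\[
u\in C^\infty\big([-T,0)\times M\big)\cap\bigcap_{s\ge0}C\big([-T,0);H^s(M)\big)
\]
whose blow-up set is exactly $E$. It has the following properties.
\begin{itemize}
\item[(i)] There is a smooth function $\theta\ge0$ on $K$, with zero set $E$, such that in Fermi coordinates $(y,z)$ near $E$,
\[
u(t,y,z)=U(\sigma,z)\Big(1+O\big((\sigma+|z|^2)^{1/4}\big)\Big),\qquad\sigma=|t|+\theta(y).
\]
In particular $|t|^{\frac1{p-1}}|u(t,x)|\to|Q(0)|>0$ for every $x\in E$.
\item[(ii)] As $t\uparrow0$, the function $u(t)$ converges in $L^2(M)$ and in $C^\infty_{\rm loc}(M\setminus E)$, while $\|\nabla u(t)\|_{L^2}\to\infty$.
\end{itemize}
\end{theorem}

Together with (A) and (B) this gives unconditional statements, such as the following.

\begin{corollary}
Each of the following sets is the blow-up set of a smooth finite energy solution of \eqref{nls}:
\begin{itemize}
\item[(a)] any nonempty compact subset of a smooth hypersurface of $\R^n$, for example an ellipse or a segment in $\R^2$, if $n\ge2$ and $5<p<5+\e_1$;
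\item[(b)] any smooth knot or link in $\R^3$, if $3<p<3+\e_2$;
\item[(c)] any nonempty compact subset of a smooth submanifold of codimension three of $\R^n$, if $n\ge4$ and $p=3$.
\end{itemize}
\end{corollary}

\begin{remark}
The Hausdorff dimension of $E$ can be any number in $[0,n-d]$. In contrast with the stationary problem \cite{MSY}, no curvature condition, non-degeneracy condition or gap condition appears. We also need no spectral assumption on $Q$. The solvability conditions of the iteration are absorbed by logarithmic terms, see Proposition \ref{onto}.
\end{remark}

\begin{remark}
When $E=K$, the limit of $u(t)$ has size $|z|^{-\alpha}$, which is locally square integrable exactly when $p>1+\frac4d$. The lower bound on $p$ is therefore natural for this type of singularity. We do not treat the borderline case $p=1+\frac4d$ of \cite{Ra,RS,HR,Zw,Go}, and we make no claim about stability. It is expected that all pairs with $0<s_c<1$ are admissible, but we do not prove this.
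\end{remark}

Several further ingredients are borrowed. Integration from the singular time, starting from a very accurate approximation, is used for example in \cite{Me,Pe}. The idea of delaying the blow-up time by a function which vanishes to high order on $E$ is taken from \cite{CMZ1,CMZ2}. Following \cite{CN}, we work with solutions which never vanish, so that the limited smoothness of the nonlinearity is harmless. The production of logarithms from the poles of a meromorphic inverse is standard in the analysis of conormal singularities \cite{Mel}.

Section \ref{s2} contains the geometric setting and the classes of functions in which we expand. In Section \ref{s3} we invert the linearized operator of the fibre and construct the approximate solution. In Section \ref{s4} we correct it to an exact solution and prove Theorem \ref{main}. The Appendix establishes the properties of $Q$ that we need.

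\section{Geometric background}\label{s2}

From now on $\tau=-t\in(0,1]$. If $M=\R^n$ we write $\jx=(1+|x|^2)^{1/2}$. If $M$ is closed we put $\jx=1$ and take the derivatives $\partial_x^\gamma$ in a fixed finite atlas. We fix a smooth function $\chi_0:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. The product $\nabla f\cdot\nabla g$ is complex bilinear.

\subsection{Fermi coordinates and the delay function}

Choose an open set $K_0\subset K$ which contains $E$ and has compact closure in $K$. For small $\delta>0$, the normal exponential map is a diffeomorphism on a neighbourhood of $\{(y,z):y\in\overline{K_0},\ |z|\le\delta\}$ in the normal bundle. Let $\cT\subset M$ be the image of $\{y\in K_0,\ |z|<\delta\}$.

By a \emph{chart} we mean a coordinate patch of $K$ together with an orthonormal frame of the normal bundle over it. In a chart $z\in\R^d$, and we write $\partial_a=\partial/\partial y_a$ and $\partial_j=\partial/\partial z_j$. Statements involving these derivatives are meant after multiplication by a cutoff function of $y$ supported in the chart.

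Let $\eta\ge0$ be a smooth function on $K$ with zero set $E$. Put $\theta=e^{-1/\eta}$, with $\theta=0$ on $E$. Each derivative of $\theta$ is the product of $\theta$ and a polynomial in $1/\eta$ with smooth coefficients. Therefore, locally uniformly on $K$,
\begin{equation}\label{theta}
|\partial_y^\gamma\theta|\le C_\gamma\,\theta^{3/4}\qquad\text{for every }\gamma .
\end{equation}

\subsection{Expansion of the Laplace--Beltrami operator}

At $z=0$ the metric is block diagonal, and its normal block is the identity. Hence in $\cT$
\begin{equation}\label{lap}
\Delta=\Delta_z+B,\qquad \nabla f\cdot\nabla g=\nabla_zf\cdot\nabla_zg+\Gamma(f,g),
\end{equation}
where, in a chart and with summation over repeated indices,
\begin{align*}
B&=b^{jk}\partial_j\partial_k+2b^{aj}\partial_a\partial_j+b^{ab}\partial_a\partial_b+c^j\partial_j+c^a\partial_a,\\
\Gamma(f,g)&=b^{jk}\partial_jf\,\partial_kg+b^{aj}(\partial_af\,\partial_jg+\partial_jf\,\partial_ag)+b^{ab}\partial_af\,\partial_bg .
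\end{align*}
All the coefficients are smooth, and $b^{jk}$ and $b^{aj}$ vanish at $z=0$. Both decompositions in \eqref{lap} are independent of the chart. We need no finer information on the metric.

\subsection{Classes of functions}

Let
\[
\HH=\big([0,\infty)\times\R^d\big)\setminus\{(0,0)\},\qquad\rho(\sigma,z)=(\sigma^2+|z|^4)^{1/4}.
\]
Smoothness on $\HH$ includes the boundary $\sigma=0$. A function $g$ on $\HH$ has \emph{degree} $\mu$ if $g(c^2\sigma,cz)=c^\mu g(\sigma,z)$ for all $c>0$. It is \emph{radial} if it depends only on $\sigma$ and $|z|$. For $\mu\in\R$, let $\cH^\mu$ be the space of finite sums of functions
\[
(\log\rho)^k\,P(z)\,g(\sigma,z),
\]
where $k\ge0$ is an integer, $P$ is a homogeneous polynomial, and $g\in C^\infty(\HH)$ is radial of degree $\mu-\deg P$. If $g$ is smooth and radial, then $\partial_jg=z_j\tilde g$ with $\tilde g$ smooth and radial. Thus
\begin{equation}\label{Hrules}
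\cH^\mu\cH^{\mu'}\subset\cH^{\mu+\mu'},\qquad\partial_\sigma\cH^\mu\subset\cH^{\mu-2},\qquad\partial_j\cH^\mu\subset\cH^{\mu-1}.
\end{equation}

Functions on $\HH$ will be regarded as functions of $(\tau,x)$ through the substitution
\[
\sigma=\tau+\theta(y).
\]
Then $\rho$ is bounded on $[0,1]\times\cT$ and vanishes exactly on $\{0\}\times E$. Moreover $\rho^2\ge\tau+\theta$.

\begin{definition}
For $m\in\R$ we define three spaces of smooth functions on $([0,1]\times\cT)\setminus(\{0\}\times E)$.
\begin{itemize}
\item $\cS^m$ consists of the functions $f$ such that
\[
|\partial_\tau^k\partial_x^\gamma f|\le C_{k,\gamma,\e}\,\rho^{m-2k-|\gamma|-\e}\qquad\text{for all $k$, $\gamma$ and $\e>0$.}
\]
\item $\cA^m$ consists of the finite sums of products $a(y)f(\sigma,z)$ of the following kind. The function $a$ is real, smooth and compactly supported in a chart, and $f\in\cH^\mu$. For some $\kappa\ge0$ with $\kappa+\mu\ge m$, the function $a$ and each of its derivatives are $O(\theta^{\kappa/2})$. For $\kappa=0$ this is no restriction on $a$.
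\item $\cP^m$ consists of the functions $f$ for which there are $f_k\in\cA^{m+k}$, $k\ge0$, with $f-\sum_{k<N}f_k\in\cS^{m+N}$ for all $N\ge0$.
\end{itemize}
\end{definition}

A change of frame turns $P(z)$ into a homogeneous polynomial with coefficients smooth in $y$. So the definition of $\cA^m$ is compatible with changes of chart. Note also that $f-f_0\in\cP^{m+1}$ in the last item.

\begin{lemma}\label{calc}
The following rules hold.
\begin{itemize}
\item[(a)] $\cA^m\subset\cP^m\subset\cS^m$. These spaces decrease as $m$ increases and are stable under conjugation. Orders add under multiplication.
\item[(b)] On $\cA^m$ and $\cP^m$, the derivatives $\partial_\tau$, $\partial_j$, $\partial_a$ lower the order by at most $2$, $1$, $\frac12$ respectively.
\item[(c)] $B\cP^m\subset\cP^{m-1}$ and $\Gamma(\cP^m,\cP^{m'})\subset\cP^{m+m'-1}$.
\item[(d)] If $v\in\cA^m$ is real and $m\ge1$, then $e^v-1\in\cP^m$ and $e^v-1-v\in\cP^{2m}$.
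\end{itemize}
\end{lemma}

\begin{proof}
For $\cA^m$, the rules for products, $\partial_\tau$ and $\partial_j$ follow from \eqref{Hrules}. For the tangential derivatives we have
\[
\partial_b(af)=(\partial_ba)f+(a\,\partial_b\theta)\,\partial_\sigma f .
\]
By \eqref{theta}, the last term has order at least $(\kappa+\frac32)+(\mu-2)$. This proves (b) for $\cA^m$. Since $\theta^{\kappa/2}\le\rho^\kappa$, every element of $\cA^m$ is $O(\rho^{m-\e})$. Applying this to its derivatives gives $\cA^m\subset\cS^m$. The statements for $\cP^m$ follow by multiplying and differentiating the expansions, keeping one more term where needed.

By Taylor's formula in $z$, a smooth function of $(y,z)$ belongs to $\cP^0$, and it belongs to $\cP^1$ if it vanishes at $z=0$. So the five terms of $B$ lower the order by at most $1,\frac12,1,1,\frac12$. The same count applies to $\Gamma$, which proves (c). Finally, (d) follows from Taylor's formula for the exponential, since $v$ is bounded and $v^k\in\cA^{km}$.
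\end{proof}

We shall also use Borel summation.

\begin{lemma}\label{borel}
If $v_j\in\cS^j$ for $j\ge1$, there is $v\in\cS^1$ with $v-\sum_{j\le N}v_j\in\cS^{N+1}$ for every $N$.
\end{lemma}

\begin{proof}
We have $|\partial_\tau^k\partial_x^\gamma\chi_0(\rho/\e)|\le C\rho^{-2k-|\gamma|}$ uniformly in $\e$. Hence $\chi_0(\rho/\e)v_j\to0$ in the Fr\'echet space $\cS^{j-1}$ as $\e\to0$. Choose $\e_j$ so small that the first $j$ seminorms of $\chi_0(\rho/\e_j)v_j$ in each of $\cS^0,\dots,\cS^{j-1}$ are at most $2^{-j}$. The function $(1-\chi_0(\rho/\e_j))v_j$ lies in every $\cS^m$. Therefore $v=\sum_j\chi_0(\rho/\e_j)v_j$ has the required property.
\end{proof}

\section{Construction of approximate solutions}\label{s3}

We look for an approximate solution of the form $e^\Phi$. With $F(u)=|u|^{p-1}u$ we have
\[
(-i\partial_\tau+\Delta)e^\Phi+F(e^\Phi)=e^\Phi\cN(\Phi),
\]
where
\[
\cN(\Phi)=-i\partial_\tau\Phi+\Delta\Phi+\nabla\Phi\cdot\nabla\Phi+e^{(p-1)\re\Phi}.
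\]
We record the identity
\begin{equation}\label{diff}
\begin{split}
\cN(\Phi+v)-\cN(\Phi)={}&-i\partial_\tau v+\Delta v+2\nabla\Phi\cdot\nabla v+\nabla v\cdot\nabla v\\
&+e^{(p-1)\re\Phi}\big(e^{(p-1)\re v}-1\big).
\end{split}
\end{equation}

\subsection{Facts on the limit equation}

The following proposition is proved in the Appendix.

\begin{proposition}\label{profile}
If $(d,p)$ is admissible, then the function $U$ in \eqref{U} extends to a smooth function on $\HH$ which has no zeros.
\end{proposition}

Consequently $U$ has a smooth radial logarithm $\Phi_0$ on $\HH$, and $\Phi_0+(\alpha+2i\omega)\log\rho$ has degree $0$. Thus
\[
\Phi_0\in\cH^0,\qquad|U|^{p-1}\in\cH^{-2},\qquad C^{-1}\rho^{-\alpha}\le|U|\le C\rho^{-\alpha}.
\]
The function $\Phi_0$ solves the limit equation
\begin{equation}\label{limit}
-i\partial_\sigma\Phi_0+\Delta_z\Phi_0+\nabla_z\Phi_0\cdot\nabla_z\Phi_0+e^{(p-1)\re\Phi_0}=0 .
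\end{equation}
Its linearization is the real linear operator
\[
Lv=-i\partial_\sigma v+\Delta_zv+2\nabla_z\Phi_0\cdot\nabla_zv+(p-1)|U|^{p-1}\re v .
\]
The next result is the key to the construction. Its point is that the solution is smooth up to $\sigma=0$, so that it contains no waves oscillating like $e^{\pm i|z|^2/4\sigma}$.

\begin{proposition}\label{onto}
For every $\mu\in\R$, the operator $L:\cH^\mu\to\cH^{\mu-2}$ is onto.
\end{proposition}

\begin{proof}
Let $W=\frac{p-1}2|U|^{p-1}$. For $\mathbf v=(v_+,v_-)$ with values in $\C^2$, set
\[
\mathbf L\mathbf v=\begin{pmatrix}
-i\partial_\sigma v_++\Delta_zv_++2\nabla_z\Phi_0\cdot\nabla_zv_++W(v_++v_-)\\[1mm]
\phantom{-}i\partial_\sigma v_-+\Delta_zv_-+2\nabla_z\overline{\Phi_0}\cdot\nabla_zv_-+W(v_++v_-)
\end{pmatrix}.
\]
This operator is complex linear. If $\mathbf L\mathbf v=(f,\bar f)$, then $v=\frac12(v_++\overline{v_-})$ solves $Lv=f$.

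Every polynomial is a combination of harmonic polynomials multiplied by powers of $|z|^2$. It is therefore enough to solve
\begin{equation}\label{goal}
\mathbf L\mathbf v=(\log\rho)^k\,Y\rho^{\lambda_0-2}\,\mathbf g,\qquad\mathbf v\in\cH^\mu\times\cH^\mu .
\end{equation}
Here $Y$ is a nonzero real homogeneous harmonic polynomial of degree $\ell$, $\lambda_0=\mu-\ell$, and $\mathbf g\in C^\infty(\HH;\C^2)$ is radial of degree $0$. We shall construct a family $\mathbf g_\lambda$ of smooth radial functions of degree $0$, meromorphic in $\lambda\in\C$, such that
\begin{equation}\label{family}
\mathbf L\big(Y\rho^\lambda\mathbf g_\lambda\big)=Y\rho^{\lambda-2}\mathbf g .
\end{equation}
Comparing the coefficients of $(\lambda-\lambda_0)^k$ in the Laurent expansions of the two sides then gives a solution of \eqref{goal}.

Put $r=|z|/\sqrt\sigma$ and $\mathbf v=Y(z)\sigma^{\lambda/2}\phi(r)$. The equation $\mathbf L\mathbf v=Y\rho^{\lambda-2}\mathbf g$ becomes
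\begin{equation}\label{ode}
\phi''+\Big(\frac{d+2\ell-1}r+\frac{ir}2J+2q\Big)\phi'+\Big(\frac{2\ell}rq-\frac{i\lambda}2J+V\Big)\phi=h_\lambda,
\end{equation}
where $h_\lambda$ is the restriction of $\rho^{\lambda-2}\mathbf g$ to $\sigma=1$, and
\[
J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
q=\begin{pmatrix}Q'/Q&0\\0&\overline{Q'}/\overline Q\end{pmatrix},\qquad
V=\frac{p-1}2|Q|^{p-1}\begin{pmatrix}1&1\\1&1\end{pmatrix}.
\]
By Proposition \ref{profile}, the functions $q/r$ and $V$ are smooth and even, they are $O(r^{-2})$ at infinity, and all their derivatives are bounded. In Steps 1 to 3, the estimates are locally uniform in $\lambda$.

\medskip
\noindent{\bf Step 1: Rapidly decreasing solutions at infinity.}
Let $\phi$ solve \eqref{ode} with zero right-hand side on $[1,\infty)$. Put $\psi_1=\phi'/r$ and $\psi_2=\phi-2iJ\psi_1$. Then
\[
\psi_1'=-\frac{ir}2J\psi_1+O\Big(\frac{|\psi_1|+|\psi_2|}r\Big),\qquad
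\psi_2'=O\Big(\frac{|\psi_1|+|\psi_2|}r\Big).
\]
Since $iJ$ is skew-Hermitian, the logarithmic derivative of $|\psi_1|^2+|\psi_2|^2$ is $O(1/r)$. So the propagator $\Pi_\lambda(r,r')$ of the first order system for $(\phi,\phi')$, which is entire in $\lambda$, satisfies $|\Pi_\lambda(r,r')|\le C(r')^C$ for $1\le r\le r'$.

Suppose that $h$ and all its derivatives decrease rapidly. Then
\begin{equation}\label{duh}
(\phi,\phi')(r)=-\int_r^\infty\Pi_\lambda(r,r')\,(0,h(r'))\,dr'
\end{equation}
defines a rapidly decreasing solution of \eqref{ode} with right-hand side $h$. By the equation, all its derivatives decrease rapidly as well. It is entire in $\lambda$ if $h$ is.

\medskip
\noindent{\bf Step 2: Solutions which are smooth up to $\sigma=0$.}
Given $c\in\C^2$, look for a formal solution
\[
\mathbf v=Y|z|^\lambda\sum_{j\ge0}c_j\,(\sigma/|z|^2)^j,\qquad c_0=c .
\]
The only derivative in $\sigma$ in $\mathbf L$ is the term $-iJ\partial_\sigma$, and the coefficients of $\mathbf L$ are smooth up to $\sigma=0$. So the equation determines $c_{j+1}$ from $c_0,\dots,c_j$. Each $c_j$ is polynomial in $\lambda$ and affine in $c$.

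Choose $\e_j>0$ so that, for $j\ge1$, the function $X\mapsto\chi_0(X/\e_j)X^jc_j$ has $C^{j-1}$ norm at most $2^{-j}$ whenever $|\lambda|,|c|\le j$. With these cutoffs and $\e_0=1$, the series converges in $C^\infty$, and its sum is entire in $\lambda$ and affine in $c$. It solves the equation up to an error which is flat at $\sigma=0$.

Flatness at $\sigma=0$ is equivalent to rapid decrease in $r$ with all derivatives. So the error can be removed by \eqref{duh}. We obtain a solution $\phi_\infty(r;\lambda,c)$ of \eqref{ode} on $[1,\infty)$ which is entire in $\lambda$ and affine in $c$. The corresponding $\mathbf v$ is smooth up to $\sigma=0$, where it equals $Y|z|^\lambda c$.

\medskip
\noindent{\bf Step 3: Solutions which are smooth at $z=0$.}
Let $D=d+2\ell$. Equation \eqref{ode} has the form $\phi''+\frac{D-1}r\phi'=\Xi$, where $\Xi$ is an affine function of $(\phi,r\phi')$ with smooth even coefficients. Given $c'\in\C^2$, successive approximation in the Volterra equation
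\[
\phi(r)=c'+\int_0^rr_1^{1-D}\int_0^{r_1}r_2^{D-1}\,\Xi\,dr_2\,dr_1
\]
gives a solution $\phi_0(r;\lambda,c')$ which is entire in $\lambda$ and affine in $c'$. As a radial function on $\R^D$ it solves an elliptic system with smooth coefficients. Hence it is smooth and even in $r$.

\medskip
\noindent{\bf Step 4: Matching.}
The conditions $\phi_0=\phi_\infty$ and $\phi_0'=\phi_\infty'$ at $r=1$ form a $4\times4$ linear system for $(c,c')$ with entire coefficients. If its determinant is not identically zero, Cramer's rule gives the family \eqref{family}.

Suppose that the determinant vanishes at a real $\lambda$. A null vector gives a nonzero $\mathbf v\in C^\infty(\HH;\C^2)$ of degree $\lambda+\ell$ with $\mathbf L\mathbf v=0$. Put $\mathbf w=(w_+,w_-)=(Uv_+,\overline Uv_-)$. Since $U$ solves the Schr\"odinger equation,
\[
|\mp i\partial_\sigma w_\pm+\Delta_zw_\pm|\le C|U|^{p-1}|\mathbf w|\le C\sigma^{-1}|\mathbf w|,
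\]
where $C$ does not depend on $\lambda$. Let $\nu=\lambda+\ell-\alpha+\frac d2$, and assume $\nu<0$. Then $\mathbf w\in C^1((0,\infty);H^2(\R^d))$, and the $L^2$ identity for the Schr\"odinger equation gives
\[
\Big|\frac d{d\sigma}\|\mathbf w(\sigma)\|_{L^2}^2\Big|\le\frac{C'}\sigma\|\mathbf w(\sigma)\|_{L^2}^2,
\]
with $C'$ independent of $\lambda$. On the other hand, homogeneity gives $\|\mathbf w(\sigma)\|_{L^2}^2=\sigma^\nu\|\mathbf w(1)\|_{L^2}^2\ne0$. Hence $|\nu|\le C'$. So the determinant does not vanish when $\lambda$ is real and sufficiently negative.
\end{proof}

The operator $L$ is real linear and acts in each fibre separately, with $\partial_\sigma=\partial_\tau$. We may therefore apply Proposition \ref{onto} to each term $a(y)f(\sigma,z)$. This gives
\begin{equation}\label{ontoA}
\text{for every $f\in\cA^{m-2}$ there is $v\in\cA^m$ with $Lv=f$.}
\end{equation}

\subsection{Local approximate solutions}

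We now regard $\Phi_0=\Phi_0(\tau+\theta(y),z)$ as an element of $\cA^0$. We construct $v_j\in\cA^j$, $j\ge1$, such that
\begin{equation}\label{induct}
\cN(\Phi_j)\in\cP^{j-1},\qquad\text{where }\Phi_j=\Phi_0+v_1+\dots+v_j .
\end{equation}

\subsubsection{The first approximation}
By \eqref{lap}, \eqref{limit} and Lemma \ref{calc}(c),
\[
\cN(\Phi_0)=B\Phi_0+\Gamma(\Phi_0,\Phi_0)\in\cP^{-1}.
\]
This is \eqref{induct} for $j=0$. The mean curvature of $K$ enters at this order through the term $c^k\partial_k\Phi_0$. Because of \eqref{ontoA}, it does not have to satisfy any condition.

\subsubsection{Higher order approximations}
Assume \eqref{induct} for some $j\ge0$. Choose $f\in\cA^{j-1}$ with $\cN(\Phi_j)-f\in\cP^j$. By \eqref{ontoA} there is $v=v_{j+1}\in\cA^{j+1}$ with $Lv=-f$. From \eqref{diff} and \eqref{lap},
\begin{align*}
\cN(\Phi_j+v)={}&\cN(\Phi_j)-f+Bv+\Gamma(2\Phi_j+v,v)\\
&+2\nabla_z(\Phi_j-\Phi_0)\cdot\nabla_zv+\nabla_zv\cdot\nabla_zv\\
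&+|U|^{p-1}\Big[e^{(p-1)\re(\Phi_j-\Phi_0)}\big(e^{(p-1)\re v}-1\big)-(p-1)\re v\Big].
\end{align*}
We apply Lemma \ref{calc}, noting that $\Phi_j-\Phi_0\in\cA^1$. The first line belongs to $\cP^j$ by (c), and the second line by (b). The bracket belongs to $\cP^{j+2}$ by (d), and $|U|^{p-1}\in\cA^{-2}$. Thus $\cN(\Phi_{j+1})\in\cP^j$, which completes the induction.

\subsection{Summary}

\begin{proposition}\label{local}
There is $\Phi_{\rm loc}\in\Phi_0+\cS^1$ such that $\cN(\Phi_{\rm loc})\in\cS^m$ for every $m$.
\end{proposition}

\begin{proof}
By Lemma \ref{borel} there is $\Phi_{\rm loc}$ with $\Phi_{\rm loc}-\Phi_j\in\cS^{j+1}$ for all $j$. We have $\nabla\Phi_j\in\cS^{-1}$ and $e^{(p-1)\re\Phi_j}\in\cS^{-2}$. So \eqref{diff} gives $\cN(\Phi_{\rm loc})-\cN(\Phi_j)\in\cS^{j-1}$, and the claim follows from \eqref{induct}.
\end{proof}

\subsection{Global approximation}

The error in Proposition \ref{local} is small only near $\{0\}\times E$. We now make it small near all of $\{0\}\times M$, and also at spatial infinity.

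Let $A=n+1$. Since $\alpha<\frac d2<A$, we have $A(p-1)\ge2$. Choose $\chi\in C_c^\infty(\cT)$ with $0\le\chi\le1$ and $\chi=1$ near $E$. Put
\begin{equation}\label{glue}
\widetilde\Phi=\chi\,\Phi_{\rm loc}-(1-\chi)A\log\jx,\qquad\varrho=\chi\rho+1-\chi,\qquad\zeta=\tau\jx^{-2}.
\end{equation}
The weight $\varrho$ is bounded and nondecreasing in $\tau$, and $\varrho\ge c\sqrt\tau$. Outside any neighbourhood of $E$, it is bounded below and $\widetilde\Phi$ is smooth up to $\tau=0$.

For $j\ge1$, let $\cF_j$ be the space of smooth functions on $(0,1]\times M$ such that
\[
|(\tau\partial_\tau)^k\partial_x^\gamma f|\le C_{k,\gamma,\nu}\,\varrho^\nu\,\zeta^j\jx^{-|\gamma|}\qquad\text{for all $k$, $\gamma$ and $\nu\ge0$.}
\]

\begin{proposition}\label{global}
There is $\Phi\in\widetilde\Phi+\cF_1$ such that $u_a=e^\Phi$ has the following properties on $(0,1]\times M$.
\begin{itemize}
\item[(i)] $C^{-1}\jx^{-A}\le|u_a|\le C\varrho^{-\alpha}\jx^{-A}$. In particular $|u_a|^{p-1}\le C/\tau$.
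\item[(ii)] $|(\tau\partial_x)^\gamma\Phi|\le C_\gamma$ for $|\gamma|\ge1$.
\item[(iii)] The error $R=-i\partial_\tau u_a+\Delta u_a+F(u_a)$ satisfies $|\partial_x^\gamma R|\le C_{\gamma,N}\,\tau^N\jx^{-N}$ for all $\gamma$ and $N$.
\end{itemize}
\end{proposition}

\begin{proof}
We first note that $\tau\cN(\widetilde\Phi)\in\cF_1$. Near $E$ this is Proposition \ref{local}. For large $|x|$, the function $\cN(\widetilde\Phi)$ is independent of $\tau$, and its derivatives of order $k$ are $O(\jx^{-2-k})$. In the remaining compact region it is smooth and $\varrho\ge c$.

Let $\Theta\in\widetilde\Phi+\cF_1$. Then $\nabla\Theta=O(\jx^{-1})$ and $e^{(p-1)\re\Theta}=O(\jx^{-2})$, with the corresponding bounds for derivatives, up to negative powers of $\varrho$. Such powers are harmless in $\cF_j$. So \eqref{diff} gives
\begin{equation}\label{gain}
\tau\big(\cN(\Theta+v)-\cN(\Theta)+i\partial_\tau v\big)\in\cF_{j+1}\qquad\text{for }v\in\cF_j .
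\end{equation}

Start from $\Theta_1=\widetilde\Phi$. Assuming that $\tau\cN(\Theta_j)\in\cF_j$, define
\[
\tilde v_j(\tau,x)=-i\int_0^\tau\cN(\Theta_j)(\tau',x)\,d\tau',\qquad\Theta_{j+1}=\Theta_j+\tilde v_j .
\]
Since $j\ge1$ and $\varrho$ is nondecreasing in $\tau$, we have $\tilde v_j\in\cF_j$. Also $-i\partial_\tau\tilde v_j=-\cN(\Theta_j)$. Hence \eqref{gain} gives $\tau\cN(\Theta_{j+1})\in\cF_{j+1}$.

The proof of Lemma \ref{borel}, with the cutoffs $\chi_0(\zeta/\e_j)$, gives $\Phi$ with $\Phi-\Theta_j\in\cF_j$ for all $j$. The operator $\tau\partial_\tau$ preserves $\cF_j$. So, by \eqref{gain}, $\tau\cN(\Phi)\in\cF_j$ for all $j$.

Now (i) holds because $\re\Phi+\alpha\log\varrho+A\log\jx$ is bounded. For (ii), near $E$ and for $|\gamma|\ge1$ we have $|\partial_x^\gamma\Phi|\le C\rho^{-|\gamma|-1}\le C\tau^{-|\gamma|}$, and elsewhere these derivatives are bounded. Finally, (iii) follows from (i), (ii) and $R=u_a\cN(\Phi)$.
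\end{proof}

\section{A fixed point argument and the proof of Theorem \ref{main}}\label{s4}

\subsection{Setting-up of the problem}

The function $u=u_a+w$ solves \eqref{nls} if
\[
-i\partial_\tau w+\Delta w+G(w)+R=0,\qquad G(w)=F(u_a+w)-F(u_a).
\]
We want $w$ to vanish at $\tau=0$, so we solve
\begin{equation}\label{fix}
w=\cD\big(G(w)+R\big),\qquad\cD f(\tau)=-i\int_0^\tau e^{-i(\tau-\tau')\Delta}f(\tau')\,d\tau' .
\end{equation}
For an integer $s\ge0$ and $0<\tau\le1$, let
\[
\|f\|_{s,\tau}=\sum_{|\beta|+|\gamma|\le s}\|x^\beta(\tau\partial_x)^\gamma f\|_{L^2}.
\]
If $M$ is closed, the factors $x^\beta$ are omitted. For functions on $(0,T]\times M$, with $T\le1$, let
\[
[f]_{s,N}=\sup_{0<\tau\le T}\tau^{-N}\|f(\tau)\|_{s,\tau}.
\]
The Sobolev inequality gives
\begin{equation}\label{sob}
\jx^A|(\tau\partial_x)^\gamma f|\le C\tau^{-n}\|f\|_{A+n+|\gamma|,\tau}.
\end{equation}

\subsection{Analysis of the linear operator}

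\begin{lemma}\label{lin}
For $N>s$ we have $[\cD f]_{s,N}\le\dfrac{C_s}{N-s}\,[\tau f]_{s,N}$, where $C_s$ does not depend on $N$ or $T$.
\end{lemma}

\begin{proof}
We claim that $\|e^{-ih\Delta}f\|_{s,\tau}\le C_s\|f\|_{s,\tau}$ for $0\le h\le\tau\le1$. On $\R^n$ this follows from the identity $xe^{-ih\Delta}=e^{-ih\Delta}(x+2ih\nabla)$. On a closed manifold, $\|f\|_{s,\tau}$ is uniformly equivalent to $\sum_{k\le s}\tau^k\|(1-\Delta)^{k/2}f\|_{L^2}$, which the flow preserves.

Moreover $\|f\|_{s,\tau}\le(\tau/\tau')^s\|f\|_{s,\tau'}$ for $\tau'\le\tau$. Hence
\[
\|\cD f(\tau)\|_{s,\tau}\le C_s[\tau f]_{s,N}\int_0^\tau(\tau/\tau')^s(\tau')^{N-1}d\tau'=\frac{C_s\tau^N}{N-s}[\tau f]_{s,N}.\qedhere
\]
\end{proof}

\subsection{The nonlinear scheme}

\subsubsection{Size of the error}
Proposition \ref{global}(iii) and Lemma \ref{lin} show that
\begin{equation}\label{err}
[\cD R]_{s,N}\le C_{s,N}\,T\qquad\text{for all $s$ and $N>s$.}
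\end{equation}

\subsubsection{Estimates for the nonlinearity}
Let $s_0=2(A+n+1)$.

\begin{lemma}\label{nonlin}
Fix $\tau\in(0,1]$, and suppose that $|w|,|\tilde w|\le\frac12|u_a|$. Then
\begin{equation}\label{lip}
\|G(w)-G(\tilde w)\|_{L^2}\le C_*\tau^{-1}\|w-\tilde w\|_{L^2}.
\end{equation}
If in addition $s\ge s_0$ and $\|w\|_{s-1,\tau}\le\Lambda\tau^n$, then
\begin{equation}\label{tame}
\|G(w)\|_{s,\tau}\le C(s,\Lambda)\,\tau^{-1}\|w\|_{s,\tau}.
\end{equation}
The constants do not depend on $\tau$.
\end{lemma}

\begin{proof}
Estimate \eqref{lip} follows from the mean value theorem and $|u_a|^{p-1}\le C/\tau$.

To prove \eqref{tame}, write $G(w)=F(u_a)g(w/u_a)$, where $g(v)=F(1+v)-1$. The function $g$ is smooth on $\{|v|\le\frac12\}$, and $g(0)=0$. By Proposition \ref{global}(ii), the operators $(\tau\partial_x)^\gamma$ multiply $F(u_a)$ and $1/u_a$ by bounded functions. So for $|\gamma|\le s$ the chain rule gives
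\[
|(\tau\partial_x)^\gamma G(w)|\le C|u_a|^{p-1}\sum|(\tau\partial_x)^{\gamma_1}w|\prod_{j=2}^k\frac{|(\tau\partial_x)^{\gamma_j}w|}{|u_a|}.
\]
The sum is finite, and in each term $k\ge1$ and $|\gamma_1|+\dots+|\gamma_k|\le|\gamma|$. We may assume that $|\gamma_1|$ is the largest order. For $j\ge2$ we then have $|\gamma_j|\le s/2$, so that $A+n+|\gamma_j|\le s-1$. By \eqref{sob} and the lower bound for $|u_a|$, each factor of the product is at most $C\Lambda$. Multiplying by $x^\beta$ and integrating gives \eqref{tame}.
\end{proof}

\subsubsection{Proof of Theorem \ref{main}}

Fix $N_0>s_0$ so large that
\[
\frac{C_{s_0}C(s_0,1)}{N_0-s_0}\le\frac12,\qquad\frac{C_0C_*}{N_0}\le\frac12 .
\]
If $[w]_{s_0,N_0}\le1$, then $\|w\|_{s_0-1,\tau}\le\tau^n$. By \eqref{sob}, also $|w|\le C\tau^{N_0-n}|u_a|$. Choose $T$ so small that the last bound gives $|w|\le\frac12|u_a|$, and that $[\cD R]_{s_0,N_0}\le\frac12$. Define
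\[
w_0=0,\qquad w_{k+1}=\cD\big(G(w_k)+R\big).
\]
By Lemma \ref{lin} and \eqref{tame}, we have $[w_k]_{s_0,N_0}\le1$ for all $k$. By Lemma \ref{lin} and \eqref{lip},
\[
[w_{k+2}-w_{k+1}]_{0,N_0}\le\tfrac12[w_{k+1}-w_k]_{0,N_0}.
\]
Hence $w_k$ converges to a solution $w$ of \eqref{fix}.

Next we bound all the norms on the same interval $(0,T]$. Let $s\ge s_0$, and suppose that $\|w_k\|_{s-1,\tau}\le\Lambda\tau^n$ for all $k$ and $\tau$. This holds for $s=s_0$. For every sufficiently large $N$, Lemma \ref{lin} and \eqref{tame} give
\[
[w_{k+1}]_{s,N}\le\tfrac12[w_k]_{s,N}+[\cD R]_{s,N}.
\]
Thus $[w_k]_{s,N}\le2[\cD R]_{s,N}$ for all $k$, which implies the hypothesis for $s+1$. By induction and \eqref{err}, we get $[w]_{s,N}<\infty$ for all $s$ and $N$. By interpolation, $w$ is continuous in $\tau$ with values in every $H^s$. In view of \eqref{sob},
\begin{equation}\label{final}
u=u_a+w=e^\Phi\big(1+O(\tau^N)\big)\qquad\text{uniformly on $M$, for every $N$.}
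\end{equation}
The function $u$ solves \eqref{nls} and has no zeros, so the equation shows that it is smooth in time as well. It belongs to $C([-T,0);H^s)$ for all $s$ by Proposition \ref{global}.

Near $E$ we have $\Phi-\Phi_0\in\cS^1+\cF_1$, so $\Phi-\Phi_0=O(\rho^{1/2})$. Together with \eqref{final} and $\tau\le\rho^2$, this proves (i). In particular every point of $E$ belongs to the blow-up set.

As $\tau\to0$, the functions $w$ and $\Phi-\widetilde\Phi$ tend to zero with all their spatial derivatives. Hence
\[
u\to u_*=e^{\widetilde\Phi(0,\cdot)}\qquad\text{in }C^\infty_{\rm loc}(M\setminus E),
\]
and the blow-up set is exactly $E$. We have $|u|\le C|z|^{-\alpha}$ near $E$ and $|u|\le C\jx^{-A}$ elsewhere. Since $2\alpha<d$, dominated convergence gives convergence in $L^2$.

It remains to show that $\|\nabla u(t)\|_{L^2}\to\infty$. By Fatou's lemma it is enough to check that $\nabla u_*\notin L^2(M\setminus E)$. At $\sigma=0$ we have $|\nabla_z\Phi_0|=|\alpha+2i\omega|/|z|$. By continuity and homogeneity, there is $\Lambda_0$ such that $|\nabla_z\Phi_0|\ge c/|z|$ for $|z|^2\ge\Lambda_0\sigma$. Also $\nabla_z(\Phi_{\rm loc}-\Phi_0)=O(\rho^{-1/2})$.

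Therefore, near a point $y_0\in E$, we have $|\nabla_zu_*|\ge c|z|^{-\alpha-1}$ wherever $|z|^2\ge\Lambda_0\theta(y)$. So for $y$ close to $y_0$, the integral of $|\nabla u_*|^2$ over the fibre at $y$ is at least $c\,\theta(y)^{s_c-1}$, with the value $+\infty$ if $\theta(y)=0$. This function of $y$ is not integrable near $y_0$, because $s_c<1$ and $\theta$ vanishes to infinite order at $y_0$. This proves (ii). \qed

\section{Appendix: Proof of Proposition \ref{profile}}

The mass identity and the two possible behaviours at infinity used below are classical, see \cite[Chapter 7]{SS}. We give the argument because we need bounds on all derivatives. In the radial variable, \eqref{Q} reads
\begin{equation}\label{Qr}
Q''+\Big(\frac{d-1}r+\frac{ir}2\Big)Q'+\frac i2(\alpha+2i\omega)Q=-F(Q).
\end{equation}

\medskip
\noindent{\bf Step 1: $Q$ has no zeros.}
Uniqueness for the radial initial value problem gives $Q(0)\ne0$. Let $m(r)=\int_0^r|Q|^2\xi^{d-1}d\xi$. Multiply \eqref{Qr} by $r^{d-1}\overline Q$, take imaginary parts and integrate. This gives
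\begin{equation}\label{flux}
r^{d-1}\im(\overline QQ')+\frac14r^d|Q|^2=\frac{s_c}2\,m(r).
\end{equation}
The right-hand side is positive for $r>0$, so $Q(r)\ne0$. By elliptic regularity $Q$ is smooth.

\medskip
\noindent{\bf Step 2: $Q=O(r^{-\alpha})$.}
By \eqref{flux} and Young's inequality,
\[
(r-1)m'\le2s_cm+4r^{d-1}|Q'|^2 .
\]
The last term is integrable. So $(r-1)^{-2s_c}m$ is bounded for $r\ge2$, that is, $m\le Cr^{2s_c}$.

The coefficient $ir/2$ in \eqref{Qr} is imaginary and $Q$ is bounded. Hence $\big|\frac d{dr}|Q'|\big|\le C(|Q'|+|Q|)$ almost everywhere for $r\ge2$. It follows that
\[
|Q'(r)|\le C\int_r^{r+1}(|Q'|+|Q|)\le Cr^{\frac{1-d}2}\big(1+m(r+1)^{1/2}\big)\le Cr^{\frac12-\alpha}.
\]
Returning to \eqref{flux}, we obtain $|Q|^2\le Cr^{-2\alpha}+Cr^{-2}|Q'|^2\le Cr^{-2\alpha}$.

\medskip
\noindent{\bf Step 3: Derivatives and the lower bound.}
For an integer $k\ge0$, let $\beta=\alpha+k+2i\omega$ and consider
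\begin{equation}\label{kum}
h''+\Big(\frac{d-1}r+\frac{ir}2\Big)h'+\frac{i\beta}2h=g,\qquad g=O(r^{-\alpha-k-2}).
\end{equation}
In the variable $-ir^2/4$, the homogeneous equation is Kummer's equation with parameters $\beta/2$ and $d/2$. By \cite[\S13.2 and \S13.7]{NIST} it has solutions $h_1$, $h_2$ such that, as $r\to\infty$,
\[
h_1\sim r^{-\beta},\quad h_1'\sim-\beta r^{-\beta-1},\quad h_2\sim e^{-ir^2/4}r^{\beta-d},\quad h_2'\sim-\tfrac{ir}2h_2 .
\]
Their Wronskian $\mathcal W=h_1h_2'-h_1'h_2$ is a nonzero multiple of $r^{1-d}e^{-ir^2/4}$. Put
\[
h_*=h_1\int_r^\infty\frac{h_2g}{\mathcal W}-h_2\int_r^\infty\frac{h_1g}{\mathcal W}.
\]
The integrands are $O(r^{-3})$ and $O(r^{2s_c-2k-3})$, and both are integrable because $s_c<1$. So $h_*$ solves \eqref{kum}, and
\[
h_*=O(r^{-\alpha-k-2}),\qquad h_*'=O(r^{-\alpha-k-1}).
\]
Every solution of \eqref{kum} has the form $c_1h_1+c_2h_2+h_*$.

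Take first $k=0$ and $h=Q$. This is allowed by Step 2, since $\alpha p=\alpha+2$. As $s_c<1$, the functions $h_1'$ and $h_*'$ are in $L^2(r^{d-1}dr)$ at infinity, while $h_2'$ is not. Hence $c_2=0$ and $Q'=O(r^{-\alpha-1})$. If $c_1$ were zero, the left-hand side of \eqref{flux} would be $O(r^{2s_c-4})$ and would tend to zero, which is impossible. So $|Q|\ge cr^{-\alpha}$ for large $r$.

Now let $k\ge1$, and assume that $Q^{(j)}=O(r^{-\alpha-j})$ for $j\le k$. Differentiate \eqref{Qr} $k$ times. Using the lower bound on $|Q|$ to estimate the derivatives of $F(Q)$, we find that $h=Q^{(k)}$ satisfies \eqref{kum}. Since $k>s_c$, the function $h_2$ is not $O(r^{-\alpha-k})$. Hence $c_2=0$ and $Q^{(k+1)}=O(r^{-\alpha-k-1})$. By induction, $Q^{(k)}=O(r^{-\alpha-k})$ for all $k$.

\medskip
\noindent{\bf Step 4: Conclusion.}
By Steps 1 and 3, for $\sigma>0$ we have
\[
|U|\ge c\rho^{-\alpha},\qquad|\partial_z^\gamma U|\le C_\gamma\rho^{-\alpha-|\gamma|}.
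\]
The equation $i\partial_\sigma U=\Delta_zU+F(U)$ then bounds every derivative $\partial_\sigma^j\partial_z^\gamma U$ on the intersection of $\{\sigma>0\}$ with any compact subset of $\HH$. Therefore $U$ extends smoothly to $\HH$, and the extension still satisfies $|U|\ge c\rho^{-\alpha}$. \qed

\begin{thebibliography}{99}

\bibitem{BMR} Y. Bahri, Y. Martel, P. Rapha\"el, Self-similar blow-up profiles for slightly supercritical nonlinear Schr\"odinger equations, \emph{Ann. Henri Poincar\'e} 22 (2021).

\bibitem{BFG} G. Baruch, G. Fibich, N. Gavish, Singular standing-ring solutions of nonlinear partial differential equations, \emph{Phys. D} 239 (2010).

\bibitem{CMZ1} T. Cazenave, Y. Martel, L. Zhao, Finite-time blowup for a Schr\"odinger equation with nonlinear source term, \emph{Discrete Contin. Dyn. Syst.} 39 (2019).

\bibitem{CMZ2} T. Cazenave, Y. Martel, L. Zhao, Solutions blowing up on any given compact set for the energy subcritical wave equation, \emph{J. Differential Equations} 268 (2020).

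\bibitem{CN} T. Cazenave, I. Naumkin, Local existence, global existence, and scattering for the nonlinear Schr\"odinger equation, \emph{Commun. Contemp. Math.} 19 (2017).

\bibitem{DKW} M. del Pino, M. Kowalczyk, J. Wei, Concentration on curves for nonlinear Schr\"odinger equations, \emph{Comm. Pure Appl. Math.} 60 (2007).

\bibitem{DS} R. Donninger, B. Sch\"orkhuber, Self-similar blowup for the cubic Schr\"odinger equation, arXiv:2406.16597.

\bibitem{Fa} C. Fan, Log-log blow up solutions blow up at exactly $m$ points, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017).

\bibitem{Gl} R. T. Glassey, On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations, \emph{J. Math. Phys.} 18 (1977).

\bibitem{Go} N. Godet, Blow up on a curve for a nonlinear Schr\"odinger equation on Riemannian surfaces, \emph{Dyn. Partial Differ. Equ.} 10 (2013).

\bibitem{HPR} J. Holmer, G. Perelman, S. Roudenko, A solution to the focusing 3d NLS that blows up on a contracting sphere, \emph{Trans. Amer. Math. Soc.} 367 (2015).

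\bibitem{HR} J. Holmer, S. Roudenko, A class of solutions to the 3D cubic nonlinear Schr\"odinger equation that blows up on a circle, \emph{Appl. Math. Res. Express} (2011).

\bibitem{KL} S. Kichenassamy, W. Littman, Blow-up surfaces for nonlinear wave equations, I, \emph{Comm. Partial Differential Equations} 18 (1993).

\bibitem{MSY} F. Mahmoudi, F. Subiabre S\'anchez, W. Yao, On the Ambrosetti--Malchiodi--Ni conjecture for general submanifolds, \emph{J. Differential Equations} 258 (2015).

\bibitem{MM} A. Malchiodi, M. Montenegro, Boundary concentration phenomena for a singularly perturbed elliptic problem, \emph{Comm. Pure Appl. Math.} 55 (2002).

\bibitem{Mel} R. B. Melrose, \emph{The Atiyah--Patodi--Singer Index Theorem}, A K Peters, 1993.

\bibitem{Me} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, \emph{Comm. Math. Phys.} 129 (1990).

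\bibitem{MRS1} F. Merle, P. Rapha\"el, J. Szeftel, Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations, \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{MRS2} F. Merle, P. Rapha\"el, J. Szeftel, On collapsing ring blow-up solutions to the mass supercritical nonlinear Schr\"odinger equation, \emph{Duke Math. J.} 163 (2014).

\bibitem{NIST} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\bibitem{Pe} G. Perelman, Blow up dynamics for equivariant critical Schr\"odinger maps, \emph{Comm. Math. Phys.} 330 (2014).

\bibitem{Ra} P. Rapha\"el, Existence and stability of a solution blowing up on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation, \emph{Duke Math. J.} 134 (2006).

\bibitem{RS} P. Rapha\"el, J. Szeftel, Standing ring blow up solutions to the $N$-dimensional quintic nonlinear Schr\"odinger equation, \emph{Comm. Math. Phys.} 290 (2009).

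\bibitem{SS} C. Sulem, P.-L. Sulem, \emph{The Nonlinear Schr\"odinger Equation: Self-Focusing and Wave Collapse}, Springer, 1999.

\bibitem{Zw} I. Zwiers, Standing ring blowup solutions for cubic nonlinear Schr\"odinger equations, \emph{Anal. PDE} 4 (2011).

\end{thebibliography}

\end{document}
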